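\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcounter{item}
\newenvironment{romlist}{\begin{list}{\it\roman{item})}{\usecounter{item}\itemsep 0pt}}{\end{list}}

\title[Creep of interfaces in random media]{Creep of interfaces in random media\\ in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{QEW, creep, pinning, metastability, random environment}
\subjclass[2020]{60K35, 60K37, 82C44}

\begin{document}
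\begin{abstract}
We study the Quenched Edwards-Wilkinson equation with thermal noise on $\Z^n$ in a field of random obstacles. For $n=3$ we prove the creep law: if the load exceeds the mean obstacle force by a small amount $\eps$, the interface moves with speed $\exp(-\beta\eps^{-1+o(1)})$ at inverse temperature $\beta$. For every $n\ge3$ we prove that the speed is positive and, up to logarithms in the exponent, at least as large as the creep formula predicts.
\end{abstract}
\maketitle

\section{Introduction}

An elastic interface in a disordered material is held back by impurities, and at zero temperature a small load does not move it at all. At positive temperature every obstacle can be passed by thermal activation. The question is then how fast the interface moves, and how much of the hysteresis caused by pinning survives.

We describe the interface by heights $u_x(t)\in\R$, $x\in\Z^n$, which evolve by the Quenched Edwards-Wilkinson (QEW) equation with thermal noise,
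\begin{equation}\label{eq:QEW}
\mathrm{d}u_x=\big(\Delta u_x+f(x,u_x)+F\big)\dd t+\sqrt{2/\beta}\dd B_x,\qquad u_x(0)=0 .
\end{equation}
Here $\Delta u_x=\sum_{y\sim x}(u_y-u_x)$, the $B_x$ are independent Brownian motions, $F$ is the load and $\beta$ is the inverse temperature. The obstacle force $f$ is specified in Conditions~\ref{cond:shape} and~\ref{cond:distr}. Its mean is $-F_0$, and we put
\[
\eps=F-F_0,\qquad \underline v=\liminf_{t\to\infty}\frac{u_0(t)}t,\qquad \overline v=\limsup_{t\to\infty}\frac{u_0(t)}t .
\]

The physical prediction goes back to \cite{Vil84,IV87,Nat87,FGLV89}. Displacing a piece of interface of diameter $r$ by a height $H$ costs an elastic energy $r^{n-2}H^2$, and the load supplies the work $\eps r^nH$. In equilibrium $H\approx r^\zeta$, where $\zeta$ is the roughness exponent. One assumes that energy barriers scale like energy differences, and that the barrier at the scale where the two terms balance sets the speed. This gives the \emph{creep law}
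\begin{equation}\label{eq:creep}
v\approx\exp(-\beta\eps^{-\mu}),\qquad \mu=\frac{n-2+2\zeta}{2-\zeta}.
\end{equation}
In our model the obstacles in the displaced region contribute an energy of order $(r^nH)^{1/2}$, so the disorder is of random-field type. One expects $\zeta=(4-n)/3$, and hence $\mu=1$, for $n<4$, and $\zeta=0$ for $n\ge4$. Laws of the form~\eqref{eq:creep} are supported by an expansion around $n=4$ \cite{CGL00} and have been observed for magnetic domain walls \cite{L98}. Both assumptions have nevertheless been questioned, and so has the positivity of the speed \cite{MG08}.

The rigorous results on driven interfaces known to us from the literature concern zero temperature. Dirr, Dondl and Scheutzow \cite{DDS11} proved pinning at small load. Depinning and positive speed, at large load or under a finite-size criterion, were obtained in \cite{CDL10,DS12,BT15,DS17,FI26}. On the equilibrium side, Dembin, Elboim and Peled \cite{DEP25}, building on \cite{DEHP24}, established $\zeta=(4-n)/3$ for ground states in a Brownian potential. Their results describe energy minima and do not address the barriers between them.

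Our goal is to prove~\eqref{eq:creep} for $n=3$. We show in Theorem~\ref{thm:creep} that, almost surely,
\[
\exp\big(-\beta\eps^{-1}|\log\eps|^{C}\big)\le\underline v\le\overline v\le\exp\big(-\beta\eps^{-1}|\log\eps|^{-C}\big)
\]
for small $\eps>0$, uniformly as the temperature tends to zero. Theorem~\ref{thm:lower} gives the lower bound, with the exponent in~\eqref{eq:creep}, in every dimension $n\ge3$.

There are two main difficulties. First, the size of energy fluctuations says nothing about barriers, since the interface might avoid every high configuration by a long sequence of small moves. We exclude this by an exploration of the medium in which fresh obstacles force a loss of free energy. Second, thermal fluctuations defeat pointwise comparison when $n\ge3$. For $n=3$ the relevant height at scale $r$ is $r^{1/3}$ and the relevant barrier is $r^{5/3}$, but moving a single site by $r^{1/3}$ costs only $r^{2/3}$. On the time scale of creep, any fixed surface at the natural distance is therefore pierced by spikes many times. In particular we cannot simply take a minimum of local supersolutions as in \cite{DDS11}. We take such a minimum at the level of Gibbs measures, and we control the number of sites above it in place of their heights.

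For slow loading, the creep law says that the excess force needed to sustain a speed $v$ is $|\log v|^{-1+o(1)}$. The part of the hysteresis due to collective pinning thus disappears at positive temperature, but only logarithmically in the loading rate.

Section~\ref{sec:sub} sets up the model and proves the lower bound on the speed. Section~\ref{sec:super} proves the upper bound, and Section~\ref{sec:concl} lists what remains open.

\section{Construction of a moving subsolution}\label{sec:sub}

Let $n\ge3$. Each column $\{x\}\times\R$ carries a row of obstacles,
\[
f(x,y)=-\sum_{j\in\Z}\xi_{x,j}\,\chi(y-j-U_x).
\]

\begin{condition}[Obstacle shape]\label{cond:shape}
The function $\chi\in C^\infty(\R)$ is non-negative, is supported in $[0,1]$, and has integral one.
\end{condition}

\begin{condition}[Obstacle distribution]\label{cond:distr}
The strengths $\xi_{x,j}\ge0$ are identically distributed, bounded and not almost surely constant. The phases $U_x$ are uniform on $[0,1]$. All these variables and the $B_x$ are independent.
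\end{condition}

Put $F_0=\E\xi_{0,0}$, $g=f+F_0$ and $V_x(y)=-\int_0^yg(x,s)\dd s$. The functions $g(x,\cdot)$ are independent, stationary and centered, and they are bounded together with their derivatives. Up to a bounded error, $V_x$ is a centered random walk with bounded steps. Hence $\sup_{|y|\le H}|V_x(y)|$ is sub-Gaussian with variance parameter $CH$ for $H\ge1$. The drift in~\eqref{eq:QEW} is Lipschitz and increasing in the neighboring heights. So there is a unique solution of polynomial growth in $x$, and the comparison principle holds for solutions driven by the same noise.

Let $\Lambda_\rho(z)=\{x\in\Z^n:|x-z|_\infty\le\rho\}$ and $\Lambda_\rho=\Lambda_\rho(0)$. For a finite set $\Lambda$ with outer boundary $\partial\Lambda$, we consider the equation with force $\kappa$ and boundary data $b$,
\begin{equation}\label{eq:box}
\mathrm{d}u_x=\big(\Delta u_x+g(x,u_x)+\kappa\big)\dd t+\sqrt{2/\beta}\dd B_x\ \text{ in }\Lambda,\qquad u=b\ \text{ off }\Lambda .
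\end{equation}
The force may depend on $x$. This dynamics is reversible for the Gibbs measure $\nu_\Lambda^{b,\kappa}\propto e^{-\beta\mathcal H}\dd u$, where
\[
\mathcal H(u)=D(u)+\sum_{x\in\Lambda}\big(V_x(u_x)-\kappa u_x\big),\qquad D(u)=\tfrac12\sum(u_x-u_y)^2,
\]
and the last sum runs over the edges meeting $\Lambda$. We write $Z(A)=\int_Ae^{-\beta\mathcal H}\dd u$, call $-\beta^{-1}\log Z(A)$ the free energy of $A$, and put $\|u\|=\max_\Lambda|u_x|$.

If $q$ is deterministic and $u$ solves~\eqref{eq:box}, then $u-q$ solves it with force $\kappa+\Delta q$ in the environment $g(x,\cdot+q_x)$. This environment has the same law as $g$. We call this \emph{tilt invariance}; it applies equally to Gibbs measures.

We use the following result of Karlin and Rinott \cite[Theorem 2.1]{KR80}.

\begin{theorem}[Four functions theorem]\label{thm:four}
Let $f_1,\dots,f_4\ge0$ be measurable functions on $\R^m$ with $f_1(u)f_2(u')\le f_3(u\vee u')f_4(u\wedge u')$ for all $u,u'$. Then $\int f_1\int f_2\le\int f_3\int f_4$.
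\end{theorem}

Since $\mathcal H$ is submodular, this has three standard consequences. The measures $\nu_\Lambda^{b,\kappa}(\,\cdot\mid u\le\ph)$ satisfy the FKG inequality. They increase stochastically with $b$, $\kappa$, $g$ and $\ph$. Finally, the free energy of $\R^\Lambda$ is a submodular function of $b$.

Let $X$ be the stationary solution of~\eqref{eq:box}, with Gibbs measure $\nu$, and let $\Theta$ be smooth and bounded with bounded gradient. The forward-backward martingale decomposition \cite{LZ88} and Doob's inequality give, for a fixed environment,
\begin{equation}\label{eq:LZ}
\E\sup_{t\le T}|\Theta(X(t))-\Theta(X(0))|^2\le CT\beta^{-1}\,\nu(|\nabla\Theta|^2).
\end{equation}

Throughout, $\beta\ge\beta_0$ for an arbitrary fixed $\beta_0>0$. The constants $c,C>0$ depend only on $n$, $\beta_0$, $\chi$ and the law of the strengths.

\begin{theorem}[Positive speed]\label{thm:lower}
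Let $n\ge3$ and $\mu=\max\{1,(n-2)/2\}$. Under Conditions~\ref{cond:shape} and~\ref{cond:distr} there are $C,\eps_0>0$ such that, for all $\beta\ge\beta_0$ and $0<\eps<\eps_0$,
\[
\underline v\ge\exp\big(-\beta\eps^{-\mu}|\log\eps|^C\big)\quad\text{almost surely.}
\]
In particular $\underline v>0$ almost surely for every $F>F_0$.
\end{theorem}

We begin by reducing both bounds on the speed to a statement about one box. Criteria of this kind, proved by renormalization, are due to Bodineau and Teixeira \cite{BT15}; see also \cite{FI26}. Our version allows for noise and for negative speeds.

\begin{definition}[Admissible box]\label{def:adm}
A supersolution with force $\kappa$ on $\Lambda_{2R}\times[0,S]$ is a continuous function $u$ such that, for $x\in\Lambda_{2R-1}$, the function $u_x-\sqrt{2/\beta}B_x$ is $C^1$ with derivative at least $\Delta u_x+g(x,u_x)+\kappa$.

We call $(R,T,v)$ \emph{admissible} at $\kappa$ if there is an event of probability at least $1-R^{-8n-10}$, depending only on $(g(x,\cdot),B_x)_{x\in\Lambda_{2R}}$, on which the following holds for all $S\le T$. Every such supersolution with $u(0)\ge0$, and with $u_x(t)\ge vt$ for $x\notin\Lambda_R$, satisfies
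\[
u_0(t)>vt-R\ \text{ on }[0,S],\qquad u_0(T)\ge vT\ \text{ if }S=T .
\]
\end{definition}

\begin{proposition}[Finite-size criterion]\label{prop:crit}
Let $R$ be large, $|v|,|\kappa|\le1$ and $1\le T\le\exp(\beta R^2)$. If $(R,T,v)$ is admissible at $\kappa$ and $\eps\ge\kappa+4n/R$, then $\underline v\ge v-C/(RT)$ almost surely. The same statement holds for the environment $-g(x,-y)$.
\end{proposition}

\begin{proof}
Let $G$ be the Green function of $-\Delta$ on $\Z^n$, and put $\Psi_z=R\sum_{y\in\Lambda_{5R}(z)}G(\cdot,y)$. Then $0\le\Psi_z\le C_1R^3$ and $-\Delta\Psi_z=R\one_{\Lambda_{5R}(z)}$. We show that
\[
R'=R^4,\qquad T'=R^4T,\qquad v'=v-8C_1R^3/T'
\]
is admissible at $\kappa'=\kappa+3n/R$, assuming only $|v|,|\kappa|\le2$.

\emph{Step 1: bad sites.} A \emph{shape} is a function $q=-R^{-2}|x|^2-\Psi_{z_1}-\dots-\Psi_{z_i}$ with $0\le i\le8$. It satisfies $\Delta q\ge-2nR^{-2}$. Let $u$ be a supersolution with force $\kappa'$. For a site $x$ and an integer $0\le j<R^4$, the function
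\begin{equation}\label{eq:cap}
\tilde u_y(t)=u_y(jT+t)-vjT-q_y+|y-x|^2/R
\end{equation}
is a supersolution with force $\kappa$ on $\Lambda_{2R}(x)$, for a tilted environment and a time-shifted noise. Call $x$ \emph{bad} for $q$ if, for some $j$, the event of Definition~\ref{def:adm} fails for these data.

Choose $z_1,z_2,\dots\in\Lambda_{R'}$ successively. Given $z_1,\dots,z_i$, let $z_{i+1}$ be the first site at $\ell^\infty$-distance more than $4R$ from them that is bad for the shape built from them. For fixed sites these events involve disjoint sets of columns. Hence $z_9$ exists with probability at most $(R^{4n+5}R^{-8n-10})^9\le\frac12(R')^{-8n-10}$.

Let $Y^z$ solve $\mathrm dY=\Delta Y\dd t+\sqrt{2/\beta}\dd B$ in $\Lambda_{5R}(z)$ with zero data. Its supremum at one site over a unit time interval is sub-Gaussian with variance parameter $C/\beta$. So $|Y^z|\le R^2$ on $[0,T']$ for all $z\in\Lambda_{R'}$, except with probability $\exp(-cR^4)$. We assume this bound, assume that $z_9$ does not exist, and let $q$ be the final shape.

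\emph{Step 2: comparison.} Let $u$ be as in Definition~\ref{def:adm} for $(R',T',v')$. We claim that, for all $x\in\Lambda_{2R'}$ and all times $t,jT\le S$,
\begin{equation}\label{eq:ind}
u_x(t)>q_x+vt-R,\qquad u_x(jT)\ge q_x+vjT .
\end{equation}
Outside $\Lambda_{R'}$ this holds because $q\le-R^6$ there. Let $t_*$ be the first time at which the first inequality fails, or $t_*=S$ if there is none.

Let $\tau$ solve $-\Delta\tau=1$ in $\Lambda_{5R}(z_i)$ with zero boundary data. In this cube $\Delta q\ge R-1$. Therefore $q+vt-R+\frac R2\tau+Y^{z_i}$ is a subsolution of the linear equation with drift $\Delta u-R/4$, of which $u$ is a supersolution. It lies below $u$ on the boundary up to time $t_*$. It also lies below $u$ initially, because $R\tau\le\Psi_{z_i}$. Since $\tau\ge cR^2$ on $\Lambda_{4R}(z_i)$, we obtain $u>q+vt$ on $\Lambda_{4R}(z_i)\times[0,t_*]$.

The remaining sites $x\in\Lambda_{R'}$ are not bad for $q$. Up to time $t_*$, the function~\eqref{eq:cap} is at least $vt$ outside $\Lambda_R(x)$. It is non-negative initially if the second inequality in~\eqref{eq:ind} holds at time $jT$. Induction on $j$ now gives both inequalities up to and including $t_*$, which proves~\eqref{eq:ind}. As $q_0\ge-8C_1R^3$, admissibility follows.

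\emph{Step 3: iteration.} We obtain admissible triples $(R_k,T_k,v_k)$ at forces below $\kappa+4n/R$, with $v_k\ge v-C/(RT)$. Moreover $T_k=R_kT_{k-1}$ and $T_{k+1}\le TR_k^{16/3}$.

Compare the solution of~\eqref{eq:QEW} with the linear equation on $\Z^n$. Except with summable probability, it is at least $-CT_{k+1}-R_k^2$ on $\Lambda_{2R_{k+1}}\times[0,T_{k+1}]$. For large $k$ it then exceeds $-R_k^{-2}|x|^2+v_kt$ on $\Lambda_{2R_{k+1}}\setminus\Lambda_{R_{k+1}}$. Also, except with probability $R_k^{-4n-5}$, no site of $\Lambda_{R_{k+1}}$ is bad for the shape $-R_k^{-2}|x|^2$. Step~2 then yields $u_0(t)\ge v_kt-R_k$ on $[0,T_{k+1}]$. Since $R_k/T_k\to0$, the Borel-Cantelli lemma completes the proof.
\end{proof}

From now on $r$ is a large integer, which will be chosen in terms of $\eps$. We put
\[
\lambda=\log r,\quad R=r^n,\quad \omega(\rho)=\max\{1,\rho^{4-n}\},\quad W(\rho)=\omega(\rho)^{1/3}\lambda^4,\quad W=W(r).
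\]
A quantity is \emph{negligible} if it is $O(r^{-p})$ for every $p$, uniformly in $\beta\ge\beta_0$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We will intersect polynomially many such events without comment. Diameters refer to the maximum norm.

Let $A\subset\{\|u\|\le H\}$ be deterministic, with $H\ge1$. Resampling the column $x$ changes the free energy $\Phi$ of $A$ by at most $\sup_{|y|\le H}|V_x(y)-V_x'(y)|$. The martingale method thus gives, conditionally on the columns outside a set $S$,
\begin{equation}\label{eq:conc}
\P\big(|\Phi-\E\Phi|\ge t\big)\le2\exp\big(-ct^2/(|S|H)\big).
\end{equation}
The same bound holds for $\sum_{x\in S}V_x(q_x)$ if $q$ is deterministic and $|q|\le H$. The next proof combines~\eqref{eq:conc} with local shifts on dyadic scales, following the method of \cite{DEHP24,DEP25}.

\begin{proposition}[Height bounds]\label{prop:height}
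Let $\Lambda\subset\Lambda_{2R}$, $\nu=\nu_\Lambda^{0,0}$ and $1\le\rho\le4R$.
\begin{romlist}
\item For $x\in\Lambda$ let $A(x)\subset\Lambda$ be a deterministic set of diameter at most $\rho$ that contains $x$. Let $\hat u_x$ be the value at $x$ of the function that is harmonic in $A(x)$ and equals $u$ elsewhere. If $0<a\le H$ and $a^4\ge H\omega(\rho)\lambda^7$, then w.o.p., for all $k\ge1$,
\[
\nu\big(\|u\|\le H,\ \#\{x:|u_x-\hat u_x|\ge a\}\ge k\big)\le\exp\big(-\beta a^2\lambda^{-4}\max\{k^{1-2/n},k\rho^{-2}\}\big).
\]
\item If $\Lambda$ has diameter at most $\rho$, then w.o.p.\ $\nu(\|u\|\ge s)\le\exp(-\beta s^2\lambda^{-5})$ for all $s\ge W(\rho)$.
\end{romlist}
\end{proposition}

\begin{proof}
For $j\ge0$ let $G_j$ be the Dirichlet Green function of $A(x)\cap\Lambda_{2^j-1}(x)$, and let $G_{-1}=0$. Put $\psi_{j,x}=G_j(x,\cdot)-G_{j-1}(x,\cdot)$. The maximum principle and the bound $G(x,y)\le C|x-y|^{2-n}$ give
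\[
0\le\psi_{j,x}\le C2^{-j(n-2)},\qquad 2D(\psi_{j,x})=\psi_{j,x}(x).
\]
With $d_{j,x}(u)=\langle\nabla\psi_{j,x},\nabla u\rangle$ we have $u_x-\hat u_x=\sum_jd_{j,x}(u)$. The sum has at most $C\lambda$ terms, all with $2^j\le C\rho$.

Let $a'=ca/\lambda$. On the event in {\it i)} there are a scale $j$, a sign, and $m=\lceil ck2^{-jn}/\lambda\rceil$ sites $x_i$ at mutual $\ell^\infty$-distance more than $2^{j+1}$, such that $\pm d_{j,x_i}(u)\ge a'$. Fix such data, with the sign $+$, and let $A$ be the event that these inequalities and $\|u\|\le H$ hold.

Let $\psi=c\,a'2^{j(n-2)}\sum_i\psi_{j,x_i}$. If $c$ is small, then $0\le\psi\le a$, and on $A$
\[
D(u-\psi)\le D(u)-t,\qquad t:=\tfrac c2\,m(a')^22^{j(n-2)} .
\]
Let $\Phi(V)$ be the free energy of $\{\|u\|\le2H\}$, and let $\tilde V_x=V_x(\cdot+\psi_x)-V_x(\psi_x)$. The substitution $u\mapsto u-\psi$ gives
\[
\nu(A)\le\exp\Big(-\beta\big[t+\textstyle\sum_xV_x(\psi_x)+\Phi(\tilde V)-\Phi(V)\big]\Big).
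\]
Given the columns outside the support of $\psi$, the variables $\Phi(\tilde V)$ and $\Phi(V)$ have the same law. This support has at most $Cm2^{jn}$ sites. By~\eqref{eq:conc}, $\nu(A)\le e^{-\beta t/2}$ except with probability $C\exp(-cm\Xi)$, where $\Xi=a^4/(\lambda^4H\omega(\rho))\ge\lambda^3$.

There are at most $r^{Cm}$ choices of the sites. So the bound on $\nu(A)$ holds for all $j$, all $m$ and all choices, except with probability $e^{-c\Xi}$. Since $a\ge\lambda^{7/3}$, the factor $r^{Cm}$ is also absorbed by $e^{-\beta t/4}$. Finally,
\[
m2^{j(n-2)}\ge\max\{2^{j(n-2)},ck2^{-2j}/\lambda\}\ge c\lambda^{-1}\max\{k^{1-2/n},k\rho^{-2}\},
\]
which proves {\it i)}. For {\it ii)} take $A(x)=\Lambda$, $k=1$, $a=2^iW(\rho)$ and $H=2a$, and sum over $i\ge0$. The exceptional probabilities $e^{-c\Xi}$ have a negligible sum.
\end{proof}

We now show that barriers are no larger than energy differences. The two-block recursion is in the style of \cite{Mar99}. Its input is a mixed difference of free energies with extremal boundary data, like the surface tension of \cite{AP19}.

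\begin{proposition}[Relaxation]\label{prop:relax}
Let $Q$ be a cube of diameter at most $r$, and let $T=\exp(\beta r^{n-2}W^2\lambda^5)$. Let $u$ solve~\eqref{eq:box} in $Q$ with $\kappa=0$, $b=0$ and initial value $-(\lambda-1)W$. Then $u(T)\ge-W$ w.o.p.
\end{proposition}

\begin{proof}
Write $\nu=\nu_Q^{0,0}$ and $H_0=2\lambda W$. Below, $H$ runs over $H_0,H_0+W,\dots$ up to $C\lambda W$.

\emph{Step 1: interaction across a rectangle.} Let $A\subset Q$ be a rectangle whose longest side, say in the first direction, has length $s\ge100$. Cut $A$ across that direction into consecutive slabs $A_1,A_2,A_3$ of width at least $s/4$. A hyperplane $\{x_1=m\}$ through the middle of $A_2$, with $m\in\Z+\frac12$, splits $\partial A_2$ into two parts. Let $\Phi(\alpha,\gamma)$ be the free energy in $A_2$ with data $\alpha$ and $\gamma$ on these parts. We claim that w.o.p., for all data bounded by $H$,
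\begin{equation}\label{eq:inter}
|\Phi(\alpha',\gamma)+\Phi(\alpha,\gamma')-\Phi(\alpha,\gamma)-\Phi(\alpha',\gamma')|\le I:=Cr^{n-2}W^2\lambda^3 .
\end{equation}

If $\alpha\le\alpha'$ and $\gamma\le\gamma'$, the mixed difference is non-negative by submodularity. It is additive in each argument along the chains $-H\le\alpha\le\alpha'\le H$ and $-H\le\gamma\le\gamma'\le H$. So it is at most
\[
I_*=\Phi(H,-H)+\Phi(-H,H)-\Phi(H,H)-\Phi(-H,-H).
\]
Passing through $\alpha\wedge\alpha'$ and $\gamma\wedge\gamma'$ gives the bound $2I_*$ for general data.

Each term of $I_*$ equals $D(q)+\sum V_x(q_x)+\tilde\Phi$. Here $q$ is the harmonic extension of the data, and $\tilde\Phi$ is the free energy with zero data in a tilted environment. By Proposition~\ref{prop:height} and~\eqref{eq:conc}, w.o.p.\ the four variables $\tilde\Phi$ lie within $(r^nH)^{1/2}\lambda$ of one constant, and the four sums are bounded by the same quantity. This quantity is at most $r^{n-2}H^2$.

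It remains to bound $D(q)$ for the data $(-H,H)$. Let $\delta(x)$ be the distance of $x$ from the boundary of $A_2$ in the directions $2,\dots,n$. Use as a competitor the function $H(x_1-m)/\min\{\delta(x),s/10\}$, truncated at $\pm H$. A line in the first direction at distance $\delta$ contributes $CH^2/\delta$, so $D(q)\le CH^2s^{n-2}\log s$. This proves~\eqref{eq:inter}.

\emph{Step 2: a Poincar\'e inequality.} Let $\Theta$ be smooth. Sample $u$ from $\nu$, obtain $u'$ by resampling $u$ in $A$, and put
\[
\mathcal Q(A,H)=\E\big[(\Theta(u)-\Theta(u'))^2;\ \|u\|,\|u'\|\le H\big].
\]
The environment is fixed here. We claim that
\begin{equation}\label{eq:rec}
\mathcal Q(A,H)\le8e^{\beta I}\big(\mathcal Q(A_1\cup A_2,H+W)+\mathcal Q(A_2\cup A_3,H+W)\big).
\end{equation}
By monotonicity and Proposition~\ref{prop:height}, a sample in any rectangle with boundary data bounded by $H$ is bounded by $H+W$ with probability at least $\frac12$.

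Fix the configuration off $A$, and let $p(\alpha,\gamma)$ be the conditional density of the heights on $A_1$ and $A_3$. By~\eqref{eq:inter},
\[
p(\alpha',\gamma')p(\alpha,\gamma)\le e^{\beta I}p(\alpha,\gamma')p(\alpha',\gamma)
\]
for arguments bounded by $H+W$. Integrating over $\|\alpha'\|\le H$ and $\|\gamma\|\le H+W$, we find
\begin{equation}\label{eq:dens}
\int_{\|\alpha'\|\le H}p(\alpha',\gamma')\dd\alpha'\le2e^{\beta I}p(\gamma'\mid\alpha)\qquad\text{for }\|\alpha\|,\|\gamma'\|\le H .
\end{equation}

Let $u''$ equal $u$ on $A_1$, equal $u'$ on $A_3$, and be resampled on $A_2$ conditionally on $\|u''\|\le H+W$. Restrict to the event $\|u\|,\|u'\|\le H$. By~\eqref{eq:dens}, the law of $(u,u'')$ is then at most $4e^{\beta I}$ times the law of the pair in $\mathcal Q(A_2\cup A_3,H+W)$. The same holds for $(u',u'')$ and $A_1\cup A_2$. This gives~\eqref{eq:rec}.

After at most $C\lambda$ steps all sides are shorter than $100$. For such a rectangle the conditional density varies on $[-H,H]^A$ by a factor of at most $e^{C\beta H^2}$. The Poincar\'e inequality on this cube gives $\mathcal Q(A,H)\le e^{C\beta H^2}\nu(|\nabla\Theta|^2)$. Altogether,
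\begin{equation}\label{eq:poinc}
\mathcal Q(Q,H_0)\le\exp(C\beta r^{n-2}W^2\lambda^4)\,\nu(|\nabla\Theta|^2).
\end{equation}

\emph{Step 3: dissipation of entropy.} Let $\pi_t=p_t\nu$ be the law of the solution with $b=0$ started from $\nu^-=\nu_Q^{-\lambda W,0}$. By comparison, $\pi_t$ lies stochastically between $\nu^-$ and $\nu$. So both $\pi_t$ and $\nu$ give negligible mass to the complement of $\Omega_0=\{\|u\|\le H_0\}$.

The function $\log p_0$ is affine in $u$. Hence the relative entropy of $\nu^-$ with respect to $\nu$ is at most $\nu^-(\log p_0)-\nu(\log p_0)\le\beta r^C$. The relative entropy of $\pi_t$ decreases at the rate $4\beta^{-1}\nu(|\nabla\sqrt{p_t}|^2)$. So $\nu(|\nabla\sqrt{p_t}|^2)\le\beta^2r^C/T$ for some $t\le T$.

By~\eqref{eq:poinc}, the variance of $\sqrt{p_t}$ on $\Omega_0$ is negligible. Therefore $\nu((\sqrt{p_t}-1)^2)$ is negligible, and so is the total variation distance between $\pi_t$ and $\nu$. This distance does not increase with time. Thus $u\ge-W$ w.o.p.\ under $\pi_T$. A sample of $\nu^-$ lies below $-(\lambda-1)W$ w.o.p., so comparison finishes the proof.
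\end{proof}

To combine such blocks without having to control spikes at intermediate times, we freeze their boundaries. This is justified by the following version of the censoring inequality of Peres and Winkler \cite{PW13}. Let $P_t$ be the semigroup of~\eqref{eq:box}, and let $P^A_t$ be the semigroup in which the sites outside $A$ are frozen.

\begin{proposition}[Censoring]\label{prop:cens}
Let $\kappa\ge0$, $\pi_0=\nu_\Lambda^{b,0}$ and $\pi_t=\pi_0P_t$. For all $A_1,\dots,A_m\subset\Lambda$, the law $\pi_{t+mT}$ stochastically dominates $\pi_tP_T^{A_1}\cdots P^{A_m}_T$. Moreover $\pi_t$ dominates $\pi_0$.
\end{proposition}

\begin{proof}
The density of $\pi_0$ with respect to $\nu=\nu_\Lambda^{b,\kappa}$ is proportional to $\exp(-\beta\kappa\sum u_x)$, so it is decreasing. All the semigroups are reversible for $\nu$ and preserve monotonicity. Hence every law that occurs has a decreasing density $p$. For a smooth, bounded, increasing $\Theta$ with bounded derivatives,
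\[
\frac{\mathrm d}{\mathrm ds}\,\nu\big(P_sp\cdot P^A_{T-s}\Theta\big)=-\beta^{-1}\sum_{x\notin A}\nu\big(\partial_xP_sp\cdot\partial_xP^A_{T-s}\Theta\big)\ge0 .
\]
The integration by parts is valid because $\nu$ has Gaussian tails and all other factors grow at most exponentially. So $(p\nu)P_T$ dominates $(p\nu)P_T^A$. Induction gives the first claim, and $A=\emptyset$ gives the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $r$ be the least large integer with $\kappa:=\lambda^{1/2}W/r^2\le\eps/2$. Let $T$ be as in Proposition~\ref{prop:relax}. Consider~\eqref{eq:box} in $\Lambda_R$ with force $\kappa$ and boundary data $-R/3$, started from the measure $\pi_0$ of Proposition~\ref{prop:cens}. By Proposition~\ref{prop:height}, the initial state lies between $-R/2$ and $0$ w.o.p. Put
\[
b_j(x)=-R/2+j-4|x|^2/R,\qquad j=0,\dots,R .
\]
We show that $u\ge b_j$ at time $j(n+1)T$, with a failure probability that grows by a uniformly negligible amount in each step. Outside $\Lambda_{R/2}$ we have $b_j\le-R/2$, and there the claim follows because $\pi_t$ dominates $\pi_0$.

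For $i=0,\dots,n$, let $\Sigma_i$ be the set of sites having some coordinate congruent to $\lfloor ir/(n+1)\rfloor$ modulo $r$. Its complement is a union of separate cubes. Let $A_i$ be the union of those contained in $\Lambda_R$. By Proposition~\ref{prop:cens}, we may carry out one step by running $P_T^{A_0},\dots,P_T^{A_n}$ in turn.

Let $X$ be the random walk with generator $\Delta$, and let $\sigma_i$ be its hitting time of $\Sigma_i$. Define $\eta_0=0$ and
\[
\eta_{i+1}(x)=\E_x\big[\eta_i(X_{\sigma_i})+\tfrac\kappa2\sigma_i\big]-W\one_{x\notin\Sigma_i}.
\]
Then $|\eta_i|\le C\kappa r^2$. Suppose that $u\ge b_j+\eta_i$ on $\Lambda_{R-ir}$ before the run in $A_i$. In a cube of $A_i$, let $q$ solve $\Delta q+\kappa=0$ with boundary data $b_j+\eta_i$. Since $\Delta b_j=-8n/R\ge-\kappa/2$, we have
\[
b_j+\eta_{i+1}+W\le q\le b_j+\eta_i+(\lambda-1)W .
\]
Tilt invariance, comparison and Proposition~\ref{prop:relax} give $u\ge b_j+\eta_{i+1}$ on $\Lambda_{R-(i+1)r}$ after the run, up to an event of negligible probability.

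Now $\eta_{n+1}(x)\ge\frac\kappa2\E_x\sigma-(n+1)W$, where $\sigma$ is the time needed to visit $\Sigma_n,\dots,\Sigma_0$ in this order. Each of the $n$ coordinates of $x$ is close to at most one of the $n+1$ residues. So one of the sets $\Sigma_i$ is at distance at least $cr$ from $x$, and $\E_x\sigma\ge cr^2$. Hence $\eta_{n+1}\ge c\lambda^{1/2}W-(n+1)W\ge1$, which completes the step.

Let $w$ solve~\eqref{eq:box} in $\Lambda_R$ with force $\kappa$ and zero initial and boundary data. Put $T_1=R(n+1)T$. By comparison, $w_0(T_1)\ge1$ w.o.p. Also, w.o.p.\ $w$ lies above the stationary solution with zero force and boundary data $-R/3$. Apply~\eqref{eq:LZ} to this solution, with a cutoff function of $u_0$ whose gradient is supported in $[-R+1,-2R/3]$. This interval has Gibbs probability at most $\exp(-\beta R^2\lambda^{-5}/9)$, while $T_1\le\exp(\beta r^{n-1})$. So $w_0>-R+1$ on $[0,T_1]$ w.o.p.

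Thus $(R,T_1,1/T_1)$ is admissible at $\kappa$. Proposition~\ref{prop:crit} gives $\underline v\ge1/(2T_1)$, and $\log(2T_1)\le2\beta r^{n-2}W^2\lambda^5\le\beta\eps^{-\mu}|\log\eps|^C$. Larger loads are covered by comparison.
\end{proof}

\section{Construction of a metastable supersolution}\label{sec:super}

From here on $n=3$, so that $W=r^{1/3}\lambda^4$ and $R=r^3$.

\begin{theorem}[Creep law]\label{thm:creep}
Let $n=3$. Under Conditions~\ref{cond:shape} and~\ref{cond:distr} there are $C,\eps_0>0$ such that, for all $\beta\ge\beta_0$ and $0<\eps<\eps_0$, almost surely
\[
\exp\big(-\beta\eps^{-1}|\log\eps|^{C}\big)\le\underline v\le\overline v\le\exp\big(-\beta\eps^{-1}|\log\eps|^{-C}\big).
\]
\end{theorem}

Only the last inequality remains to be proved. The first component shows that a spike with a small base can be removed at a gain in free energy. It is an analogue for Gibbs measures of De Giorgi's truncation argument.

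\begin{proposition}[Removing spikes]\label{prop:shave}
Fix $\Lambda\subset\Lambda_{2R}$, a cube $Q=\Lambda_\rho(z)$ with $1\le\rho\le r$, and numbers $y\in\R$, $L\ge1$ and $a$ with $a^3\ge L\rho\lambda^{16}$. Consider a constant force $|\kappa|\le La/\rho^2$ and boundary data that are at most $y$ on $Q\setminus\Lambda$. Then w.o.p.\ the following holds for all $k\ge1$ and all measurable sets $\mathcal C,\mathcal C'$ of configurations. Suppose that every $u\in\mathcal C$ satisfies
\begin{romlist}
\item $u\le y+La$ on $Q\cup\partial Q$,
\item $\#\{x\in Q:u_x>y\}\le\rho^3L^{-3}\lambda^{-11}$,
\item $\#\{x\in\Lambda_{\rho/2}(z):u_x\ge y+a\}\ge k$,
\item lowering some heights of $u$ in $Q\cap\Lambda$ to values above $y$ always gives an element of $\mathcal C'$.
\end{romlist}
Then $Z(\mathcal C)\le\exp(-\beta a^2\lambda^{-7}k^{1/3})\,Z(\mathcal C')$.
\end{proposition}

\begin{proof}
Let $p(x)=La\sum_{i=1}^3(2|x_i-z_i|/\rho-1)_+^2$. It vanishes on $\Lambda_{\rho/2}(z)$, is at least $La$ on $\partial Q$, and satisfies $0\le\Delta p\le24La/\rho^2$. Put $m_*=\lceil\log_2|Q|\rceil+2$ and $a'=a/m_*$. Let $N_m(u)$ be the number of $x\in Q$ with $u_x\ge y+p(x)+ma'$.

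For $u\in\mathcal C$ we have $N_1\le|Q|$ and $N_{m_*}\ge k$. So $N_{m+1}\ge N_m/2$ for some $1\le m<m_*$. Hence $\mathcal C$ is covered by at most $C\lambda^2$ sets
\[
A=\{u\in\mathcal C:N_{m+1}\ge k',\ N_m\le4k'\},
\]
where $k'$ is a power of two with $k/2<k'\le\rho^3L^{-3}\lambda^{-11}$.

Fix one of these sets and put $q=y+p+(m+\frac12)a'$. Let $\nu'$ be the Gibbs measure in $Q\cap\Lambda$ with boundary data $q$ and force $-\Delta q$, and let $\mathcal H'$ be its Hamiltonian. Define
\[
A'=\{\|b-q\|\le a'/4\},\qquad A''=\big\{\|b-q\|\le La,\ \#\{b-q\ge a'/2\}\ge k'\big\}.
\]
These reference measures do not depend on $\mathcal C$. By tilt invariance and Proposition~\ref{prop:height}, w.o.p.
\[
\nu'(A')\ge\tfrac12,\qquad \nu'(A'')\le\exp\big(-c\beta a^2\lambda^{-6}(k')^{1/3}\big).
\]

Let $u\in A$ and $b\in A'$. We take maxima and minima on $Q\cap\Lambda$ only. Then $u\wedge b\in\mathcal C'$ and $u\vee b\in A''$. Since $u\le q$ on $\partial(Q\cap\Lambda)$, submodularity gives
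\[
\mathcal H(u\wedge b)+\mathcal H'(u\vee b)\le\mathcal H(u)+\mathcal H'(b)+\sum_{x\in Q\cap\Lambda}(\kappa+\Delta q_x)(u_x-b_x)_+ .
\]
The last sum has at most $4k'$ non-zero terms. It is therefore at most $100L^2a^2k'/\rho^2\le100a^2\lambda^{-22/3}(k')^{1/3}$.

Apply Theorem~\ref{thm:four} with the heights outside $Q$ fixed, and then integrate over these heights. We obtain
\[
Z(A)\,\nu'(A')\le\exp\big(100\beta a^2\lambda^{-22/3}(k')^{1/3}\big)\,\nu'(A'')\,Z(\mathcal C').
\]
Summing over $m$ and $k'$ proves the claim.
\end{proof}

Next we construct the local solutions. Let $r$ be a power of two, and set
\begin{gather*}
H=\lambda^2W=r^{1/3}\lambda^6,\qquad \kappa=H/r^2,\qquad \Gamma=r^{5/3}\lambda^{-920},\\
h=H\lambda^{-45},\qquad \ell=r\lambda^{-300},\qquad K=r^3H\lambda^{-44},\qquad k_0=\ell^3\lambda^{-150},\qquad k_1=k_0/250 .
\end{gather*}
We round $\ell$ down to a power of two, $h$ up to an integer, and $K$ down to a multiple of $h\ell^3$. This only affects constants. The number $\Gamma$ will be the height of the barrier. Note that $\sqrt K$ is of order $r^{5/3}\lambda^{-19}$.

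Partition $\Z^3$ into the \emph{cells} $Q=x+[0,\ell)^3$, $x\in\ell\Z^3$. Let $Q^*$ be the union of $Q$ and its $26$ neighbors. For $z\in(r/4)\Z^3$ consider the box $\Lambda=z+[-r,r)^3$ with force $\kappa$ and boundary data $q_x=\kappa|x-z|^2$. It consists of $N\le C\lambda^{900}$ cells, so
\begin{equation}\label{eq:NG}
N\Gamma=o(\sqrt K).
\end{equation}
The function $q$ is at least $H$ on $\partial\Lambda$, and it varies by $o(h)$ on each $Q^*$.

\begin{definition}[Ceilings]\label{def:ceil}
Let $\ph^0$ equal $\lceil\max_Qq+W\rceil$ on each cell $Q\subset\Lambda$. A \emph{ceiling} $\ph$ is obtained from $\ph^0$ by raising some cells by multiples of $h$. Write $\ph_Q$ for its value on $Q$, $X(\ph)$ for the union of the raised cells, and $|\ph|=\sum_x(\ph_x-\ph^0_x)$. Put
\begin{gather*}
\nu_\ph=\nu_\Lambda^{q,\kappa}(\,\cdot\mid u\le\ph),\qquad \Phi(\ph)=-\beta^{-1}\log Z(u\le\ph),\\
E_Q(y)=\big\{\#\{x\in Q^*\cap\Lambda:u_x\ge y\}\ge k_1\big\}.
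\end{gather*}
\begin{romlist}
\item A cell $Q$ is \emph{unstable} if $\nu_\ph(E_Q(\ph_Q-2h))\ge e^{-\beta\Gamma}$. The ceiling is \emph{stable} if no cell is unstable.
\item The ceiling is \emph{legal} if $\nu_\ph(E_Q(\ph_Q-3h))\ge e^{-\beta\Gamma}$ for every raised cell $Q$.
\item The ceiling is \emph{tight} if $\nu_\ph\big(\sum_{x\in X(\ph)}(\ph_x-u_x+2)\le K\lambda^{-1/2}\big)\ge\frac14e^{-\beta N\Gamma}$.
\end{romlist}
\end{definition}

By monotonicity, raising an unstable cell by $h$ preserves legality. Tightness says that the interface can follow the ceiling almost everywhere at a small cost.

\begin{proposition}[Legal ceilings]\label{prop:legal}
W.o.p., every legal ceiling with $|\ph|\le r^3H\lambda^{-12}$ has the following properties.
\begin{romlist}
\item $\ph\le q+H/4$.
\item $\Phi(\ph^0)-\Phi(\ph)\le200rH^2$ and $\nu_\ph(u\ge q-W)\ge\frac12$.
\item $\ph$ is tight.
\end{romlist}
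\end{proposition}

\begin{proof}
{\it i)} Suppose that $s=\max(\ph-q)>H/4$, and that the maximum is attained at a site $z'$ of the cell $Q$. This cell is raised, since $\ph^0\le q+2W$. Choose $\rho=cr$ so small that $q$ varies by at most $H/100$ on $\Lambda_{\rho+1}(z')$. Let $y$ be an integer nearest to $q_{z'}+s/2$, and let $a\in(s/8,s/4]$ be a power of two. There are only polynomially many possible values of $(z',y,a)$.

If $u\le\ph$, then $u\le y+8a$ on $\Lambda_{\rho+1}(z')$. Moreover $u_x>y$ in this cube forces $\ph_x-\ph^0_x\ge s/4$, which happens at no more than $16r^3\lambda^{-12}$ sites. On $E_Q(\ph_Q-3h)$ at least $k_1$ sites of $Q^*$ have height at least $y+a$. Apply Proposition~\ref{prop:shave} with $L=8$ and $\mathcal C'=\{u\le\ph\}$. It gives
\[
\nu_\ph(E_Q(\ph_Q-3h))\le\exp(-c\beta H^2\lambda^{-7}k_1^{1/3})\le\exp(-c\beta r^{5/3}\lambda^{-345}).
\]
This contradicts legality.

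{\it ii)} Let $\nu^0=\nu_\Lambda^{q,-6\kappa}$. Under $\nu^0$, the field $u-q$ has the Gibbs measure with zero force and zero data in a tilted environment. So w.o.p.\ $\nu^0(\|u-q\|\le W)\ge\frac34$. The measure $\nu_\ph$ dominates $\nu^0(\,\cdot\mid u\le\ph^0)$, which gives the second claim.

The density of $\nu_\ph$ with respect to $\nu^0$ is proportional to $\exp(7\beta\kappa\sum(u_x-q_x))\one_{u\le\ph}$. The exponent is at most $56\beta rH^2$ on $\{u\le\ph\}$. It is at least $-56\beta rH^2$ on $\{\|u-q\|\le W\}$, which is contained in $\{u\le\ph^0\}$. This gives the first claim, and also
\begin{equation}\label{eq:budget}
\nu_\ph\le\exp(200\beta rH^2)\,\nu^0 .
\end{equation}

{\it iii)} Let $A$ be the event that $u\ge q-W$ and that $E_Q(\ph_Q-3h)$ occurs for all raised cells. By the FKG inequality, $\nu_\ph(A)\ge\frac12e^{-\beta N\Gamma}$. On $A\cap\{u\le\ph\}$ we have $\|u-q\|\le H$ and $\ph-u\le H$.

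Partition $\Lambda$ into cubic tiles of side $\ell'$, a power of two of order $r\lambda^{-200}$. On each tile, let $\hat u$ be the harmonic extension of $u-q$ from the boundary of the tile. Call $x$ \emph{exceptional} if $|u_x-q_x-\hat u_x|\ge h$. We use Proposition~\ref{prop:height}~{\it i)} with $a=h$, $\rho=\ell'$ and $k=r^3\lambda^{-200}$. The event that $\|u-q\|\le H$ and that at least $k$ sites are exceptional has $\nu^0$-probability at most $\exp(-c\beta rH^2\lambda^{106})$. By~\eqref{eq:budget}, with $\nu_\ph$-probability at least $\frac14e^{-\beta N\Gamma}$ the event $A$ occurs and fewer than $k$ sites are exceptional. Fix such a configuration.

Call a cell $Q$ \emph{regular} if $Q^*$ contains fewer than $k_1$ exceptional sites and lies at distance at least $\ell'\lambda^{-50}$ from the complement of its tile. The other cells have total volume at most $Cr^3\lambda^{-50}+27\ell^3k/k_1\le Cr^3\lambda^{-50}$.

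Let $Q$ be regular and raised. The gradient estimate for harmonic functions shows that $q+\hat u$ varies by at most $h$ on $Q^*$. Since $E_Q(\ph_Q-3h)$ occurs, some non-exceptional site of $Q^*$ has height at least $\ph_Q-3h$. So all non-exceptional sites of $Q$ have height at least $\ph_Q-6h$. Consequently
\[
\sum_{x\in X(\ph)}(\ph_x-u_x+2)\le Cr^3h+CH(r^3\lambda^{-50}+k)\le CK/\lambda .\qedhere
\]
\end{proof}

We can now produce a barrier. Suppose the ceiling can be raised through a fresh volume $K$. Then, with probability bounded below, this is still possible if the new obstacles are stronger by $K^{-1/2}$ on average. In that case the true free energy drops by about $\sqrt K$, and Proposition~\ref{prop:legal} limits the number of such drops. Changing the law along an exploration is a familiar device in percolation; see for instance \cite{DM23}.

\begin{proposition}[Local solution]\label{prop:local}
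W.o.p.\ there is a stable ceiling $\ph$ with $q\le\ph\le q+H/4$ and $\nu_\ph(u\ge-W)\ge\frac12$.
\end{proposition}

\begin{proof}
Reveal all phases $U_x$. Given a ceiling $\ph$, reveal the strengths $\xi_{x,j}$ with $j+U_x<\ph_x$. These data determine $\nu_\ph$ and $\Phi(\ph)$. A \emph{move} raises the first unstable cell by $h$, and reveals exactly $h\ell^3$ new strengths. Say that the exploration \emph{halts} at $\ph$ if $\ph$ is stable or is not tight. This too is determined by the revealed data.

Let $\eta=1/(8\sqrt K)$. Attach to each obstacle an independent copy $\xi'$ of its strength $\xi$, and mark the obstacle independently with probability $\eta$. Put $\xi^+=\max\{\xi,\xi'\}$ if it is marked and $\xi^+=\xi$ otherwise. Let $\delta=\xi^+-\xi\ge0$.

The law of $\max\{\xi,\xi'\}$ has density at most $2$ with respect to the law of $\xi$. So the density of the law of $\xi^+$ lies in $[1-\eta,1+\eta]$. The laws of $K$ independent copies of $\xi^+$ and of $\xi$ therefore differ in total variation by at most $\frac12((1+\eta^2)^K-1)^{1/2}\le\frac18$. Since $\xi$ is bounded and not constant, we also have
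\begin{equation}\label{eq:delta}
\E\delta\ge c\eta,\qquad \E\delta^2\le C\eta,\qquad \E[\delta\mid\xi^+]\le C\eta .
\end{equation}

Starting from $\ph^0$, we explore in rounds. Consider a round that starts from a ceiling $\ph$ at which the exploration has not halted.
\begin{itemize}
\item An \emph{ordinary} round makes moves until it halts or has revealed $K$ new strengths.
\item A \emph{handicapped} round does the same, except that every strength newly revealed in this round is replaced by $\xi^+$ when stability and tightness are tested.
\end{itemize}
We perform an ordinary round if, given the past, it would end at a halting ceiling with probability at least $\frac14$. Otherwise we perform a handicapped round. After each round we return to the true strengths. Stronger obstacles lower $\nu_\ph$, so every move raises a cell that is truly unstable. Hence all ceilings are legal.

Consider a handicapped round. Given the past, the pairs $(\xi_i,\xi_i^+)$, listed in the order in which they are revealed, are independent copies of $(\xi,\xi^+)$. If the round stops early, we extend the list to length $K$ by further copies. The two kinds of rounds apply the same algorithm, one to $(\xi_i)$ and the other to $(\xi_i^+)$. So with probability at least $\frac34-\frac18$ the handicapped round does not halt. On this event, which we call $S$, it reveals $K$ obstacles. It ends at a ceiling $\ph'$ that is tight for the modified strengths.

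Let $Z^+$ and $\nu^+_{\ph'}$ refer to the modified strengths, and let $A$ be the event in the definition of tightness of $\ph'$. Suppose the $i$th new obstacle has the index $(x,j)$. Put
\[
\Theta_i(u)=\int_{-\infty}^{u_x}\chi(y-j-U_x)\dd y\in[0,1],\qquad \theta_i=\nu^+_{\ph'}(\Theta_i\mid A).
\]
In column $x$, at most $\ph'_x-u_x+2$ new obstacles have $\Theta_i(u)<1$. So $\sum_i(1-\theta_i)\le K\lambda^{-1/2}$ on $S$. By Jensen's inequality,
\[
\frac{Z(u\le\ph')}{Z^+(u\le\ph')}=\nu^+_{\ph'}\big(e^{\beta\sum_i\delta_i\Theta_i}\big)\ge\tfrac14e^{-\beta N\Gamma}e^{\beta\sum_i\delta_i\theta_i}.
\]
Also $Z^+(u\le\ph')\ge Z^+(u\le\ph)=Z(u\le\ph)$. Therefore
\[
\Phi(\ph)-\Phi(\ph')\ge\sum_i\delta_i-\sum_i(1-\theta_i)\delta_i-N\Gamma-\beta^{-1}\log4 .
\]

By~\eqref{eq:delta} and Chebyshev's inequality, the first sum is at least $c\sqrt K$ with probability $1-o(1)$. Given the past, $S$ and the $\theta_i$ are functions of $(\xi_i^+)$. So the expectation of the second sum on $S$ is at most $C\eta K\lambda^{-1/2}=o(\sqrt K)$. In view of~\eqref{eq:NG}, a handicapped round lowers $\Phi$ by $c\sqrt K$ with conditional probability at least $\frac12$.

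Call a round a success if it lowers $\Phi$ by $c\sqrt K$, or if the exploration has halted by its end. Each round is a success with conditional probability at least $\frac14$. Among $J=\lfloor\lambda^{32}\rfloor$ rounds there are thus at least $J/8$ successes w.o.p.

All ceilings reached in these rounds satisfy $|\ph|\le JK\le r^3H\lambda^{-12}$, so Proposition~\ref{prop:legal} applies to them. No round increases $\Phi$, and $J\sqrt K/(rH^2)\to\infty$. By Proposition~\ref{prop:legal}~{\it ii)}, the exploration has therefore halted w.o.p. The ceiling at which it halts is tight by {\it iii)}, so it is stable. The remaining claims are {\it i)} and {\it ii)}.
\end{proof}

It remains to glue the local solutions. As in \cite{DDS11} we take their minimum, and Proposition~\ref{prop:shave} then turns the ceiling into a barrier for the free dynamics.

\begin{proof}[Proof of Theorem~\ref{thm:creep}]
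Let $r$ be the largest power of two with $\kappa=H/r^2\ge2\eps$. We work in $\Lambda_R$ with force $\kappa$ and boundary data $-W$. From now on $\nu$ and $Z$ refer to this system.

\emph{Step 1: the minimum of the ceilings.} W.o.p., Proposition~\ref{prop:local} provides a stable ceiling $\ph^z$ for each $z\in(r/4)\Z^3\cap\Lambda_{2R}$. Let $\ph_Q$ be the minimum of $\ph^z_Q$ over the boxes that contain $Q$, and put $\nu_\ph=\nu(\,\cdot\mid u\le\ph)$. Every site within distance $r$ of $\Lambda_R$ has a center $z$ with $\kappa|x-z|^2\le H/16$. So $W\le\ph\le H/2$ at these sites.

Let $Q$ be a cell at distance at most $\ell$ from $\Lambda_R$, and let $z$ attain the minimum at $Q$. Then $\kappa|x-z|^2\le H/2$ on $Q$, so $Q^*$ lies in the box centered at $z$. On the boundary of that box, the local boundary data are at least $H$ and hence exceed both $\ph$ and $-W$. Inside the box, $\ph\le\ph^z$. So on the intersection of the box with $\Lambda_R$, the measure $\nu_\ph$ is dominated by the local measure conditioned on $u\ge-W$ at the sites outside $\Lambda_R$. This conditioning has probability at least $\frac12$. By stability,
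\begin{equation}\label{eq:stable}
\nu_\ph\big(\#\{x\in Q^*\cap\Lambda_R:u_x\ge\ph_Q-2h\}\ge k_1\big)\le2e^{-\beta\Gamma}.
\end{equation}

\emph{Step 2: a bottleneck.} Put $\psi_x=\min\{\ph_Q:x\in Q^*\}-h$. Let $\vartheta$ be smooth and non-decreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Define
\begin{gather*}
S_Q(u)=\sum_{x\in Q^*\cap\Lambda_R}\vartheta(u_x-\psi_x),\\
\mathcal A=\{\max_QS_Q\le k_0,\ \max u\le R/4\},\qquad \mathcal B=\mathcal A\cap\{\max_QS_Q\ge k_0/2\}.
\end{gather*}
If $S_Q\ge k_0/2$, then the event in~\eqref{eq:stable} occurs for one of the $125$ cells $Q'$ such that $(Q')^*$ meets $Q^*$. Hence
\begin{equation}\label{eq:hard}
\nu_\ph\big(\max_QS_Q\ge k_0/2\big)\le r^Ce^{-\beta\Gamma}.
\end{equation}

We now remove the ceiling. Let $\mathcal D$ be $\mathcal A$ or $\mathcal B$, and let $a=2^ih\le R$ with $i\ge0$. Let $\mathcal C$ be the set of $u\in\mathcal D$ for which $\max(u-\ph+h)$ lies in $[a,2a)$ and is attained in a given cell $Q$. We apply Proposition~\ref{prop:shave} to a cube $\Lambda_\ell(z')\subset Q^*$ with $Q\subset\Lambda_{\ell/2}(z')$, taking
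\[
y=\ph_Q-h,\qquad L=\lambda^{46},\qquad k=1,\qquad \mathcal C'=\mathcal D .
\]
Its hypotheses are satisfied:
\begin{itemize}
\item $a^3\ge r\lambda^{-117}\ge L\ell\lambda^{16}$, and $\kappa\le La/\ell^2$;
\item $u\le y+2a+H/2\le y+La$ on $Q^*$;
\item $y\ge\psi$ on $Q^*$, so at most $S_Q\le k_0$ sites of $Q^*$ lie above $y$;
\item for the same reason, lowering heights in $Q^*$ to values above $y$ changes none of the sums $S_{Q'}$.
\end{itemize}
There are polynomially many choices of $(z',y,a)$. So w.o.p.\ $Z(\mathcal C)\le\exp(-\beta a^2\lambda^{-7})Z(\mathcal D)$ for all $Q$ and $a$. Summing over $Q$ and $a$ gives
\[
Z(\mathcal D)\le2Z(\mathcal D\cap\{u\le\ph\}),\qquad Z(\mathcal A\cap\{\max u\ge R/8\})\le e^{-\beta\Gamma}Z(\mathcal A).
\]
Together with~\eqref{eq:hard}, this yields
\begin{equation}\label{eq:neck}
\nu(\mathcal B)+\nu(\mathcal A\cap\{\max u\ge R/8\})\le r^Ce^{-\beta\Gamma}\,\nu(u\le\ph).
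\end{equation}

\emph{Step 3: the exit time.} Let $\varsigma$ be a smooth function with values in $[0,1]$, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Put
\[
\Theta(u)=\prod_Q\varsigma(S_Q/k_0)\prod_{x\in\Lambda_R}\varsigma(4u_x/R).
\]
Then $\Theta$ vanishes off $\mathcal A$. Its gradient is bounded by $r^C$ and is supported on the two sets in~\eqref{eq:neck}.

Let $X$ be the solution started from $\nu_\ph$. By~\eqref{eq:hard}, $\Theta(X(0))=1$ w.o.p. The law of $X$ is that of the stationary solution conditioned on $X(0)\le\ph$. By~\eqref{eq:LZ} and~\eqref{eq:neck}, the probability that $\Theta(X)$ passes from $1$ to $0$ before time $T=e^{\beta\Gamma/2}$ is at most $r^Ce^{-\beta\Gamma/2}$. So $X\le R/4$ on $[0,T]$ w.o.p.

Moreover, $\nu_\ph$ dominates $\nu_{\Lambda_R}^{-R/8,0}(\,\cdot\mid u\le\ph)$. By Proposition~\ref{prop:height}, $X(0)\ge-R/4$ w.o.p. Comparison and a vertical shift by $R/4$ now give the following statement. The solution in $\Lambda_R$ with force $\kappa$ and zero initial and boundary data stays below $R/2$ on $[0,T]$ w.o.p.

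\emph{Step 4: the speed.} Let $u$ be a subsolution with force $\kappa-3/R$, with $u(0)\le0$ and with $u\le R/2$ outside $\Lambda_R$. Then $u-|x|^2/(2R)$ is a subsolution with force $\kappa$ in a tilted environment, and its initial and boundary data are non-positive. By Step~3, w.o.p.\ every such $u$ satisfies $u_0\le R/2$ up to time $T$.

Thus $(R,T,-R/(2T))$ is admissible at $-\kappa+3/R$ for the equation satisfied by $-u$. We have $\eps\le\kappa-15/R$. Proposition~\ref{prop:crit} therefore gives
\[
\overline v\le R/T=r^3e^{-\beta\Gamma/2}\quad\text{almost surely.}
\]
Since $\Gamma\ge c\,\eps^{-1}\lambda^{-914}$ and $\lambda\le|\log\eps|$, the theorem follows.
\end{proof}

\section{Conclusions}\label{sec:concl}

For $n=3$, we have shown that the speed under a small excess load follows the creep law with exponent one. The energy fluctuation at the scale selected by the load thus also gives the size of the barriers, and rare regions do not change the resulting speed beyond logarithms in the exponent. In all dimensions $n\ge3$, the interface has positive speed at every positive temperature as soon as the load exceeds the mean obstacle force.

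Several questions remain. We have not determined the true logarithmic corrections, and we have not shown that $\underline v=\overline v$. For $n\ge4$ we have only the lower bound, because the exploration needs a roughness that grows as a power of $r$; we do not claim that this bound is sharp. Dimensions one and two, where the Green function is unbounded, are not treated here. Finally, Proposition~\ref{prop:local} uses the random-field nature of the disorder in an essential way. For short-range or periodic potentials, matching barriers will require a different argument.

\end{document}
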